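\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}\newcommand{\wh}{\widehat}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\fw}{\mathfrak w}\newcommand{\fa}{\mathfrak a}

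\title{Quantum Brownian motion in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a quantum particle on $\bZ^d$, $d\ge3$, that interacts through a pair
potential with an ideal gas of quantum atoms in thermal equilibrium. The particle
has no internal degree of freedom, and the whole system obeys the Schr\"odinger
equation. For an open set of parameters, which contains every value of the mass
and arbitrarily long mean free paths, we prove diffusion as $t\to\infty$
\emph{with all parameters held fixed}. The Wigner distribution converges to a
solution of the heat equation, the mean square displacement grows linearly, and
the outcomes of successive position measurements converge to a Brownian motion.
To leading order the diffusion coefficient is that of the linear Boltzmann
equation. For a particle moving on the boundary of the gas the same holds in
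every dimension, for every mass and every density, once the coupling is weak.
\end{abstract}

\section{Introduction}

Einstein's theory attributes the wandering of a suspended grain to its collisions
with the surrounding molecules. It treats these collisions as independent, which
the equations of motion do not guarantee. A molecule can be met twice, and at the
second meeting it carries information about the first. To derive Brownian motion
from a Hamiltonian one has to show that this memory is harmless.

Usually the memory is removed by sending a parameter of the model to a limit. For
a classical particle in an ideal gas, D\"urr, Goldstein and Lebowitz \cite{DGL}
obtained the Ornstein--Uhlenbeck process as the mass ratio diverges. Bodineau and
Le Bris \cite{BL} obtained the linear Landau equation as the gas becomes dense and
the interaction weak. The theorem of Bunimovich and Sinai \cite{BS} on the
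periodic Lorentz gas is of a stronger kind, since only the time tends to infinity.
Our aim is a result of this second kind in quantum mechanics.

For a quantum particle among static impurities with coupling constant $\lambda$,
the linear Boltzmann equation holds at times of order $\lambda^{-2}$
\cite{Sp,EY}. Erd\H os, Salmhofer and Yau \cite{ESY1,ESY2} went past this scale
and derived the heat equation at times $\lambda^{-2-\alpha}$, for a small
$\alpha>0$, in the limit $\lambda\to0$. Other methods were found by Hern\'andez
\cite{He} and by Black, Drogin and Hern\'andez \cite{BDH}. The latter reach every
$\alpha<2/9$ in three dimensions, in a time averaged sense. Absolutely continuous
spectrum at fixed weak disorder has recently been announced in \cite{OAI}. It is
explained in \cite{ESY1} that bounds on individual Feynman graphs cannot work
beyond the time $\lambda^{-4}$, so longer times require a resummation that uses
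cancellations between graphs.

In Einstein's picture the scatterers move. The quantum version of his model, a
particle in a Hamiltonian heat bath, is one of the problems surveyed in
\cite{E2}. For a bath of phonons, Erd\H os \cite{E1} derived the Boltzmann
equation in the kinetic limit. Diffusion for all times was proved by Kang and
Schenker \cite{KS} for a potential driven by a Markov process, and by De Roeck,
Fr\"ohlich and Pizzo \cite{DFP} when each lattice site carries its own reservoir
with exponentially decaying correlations. The results closest to ours concern a
single bath filling the space. They are due to De Roeck and Fr\"ohlich \cite{DF}
for $d\ge4$ and to De Roeck and Kupiainen \cite{DK} for $d\ge3$. In both, the bath
is a linearly coupled Bose field and the particle is given an internal degree of
freedom. Its mass is of order $\lambda^{-2}$, so that it travels only a bounded
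number of lattice spacings between collisions.

Here we treat the model that Einstein had in mind, a structureless particle in a
gas of atoms. It can be viewed as a quantum Lorentz gas whose Poisson distributed
obstacles are themselves quantum particles of finite mass. It is also the setting
of the physical theory of collisional decoherence \cite{VH}. The bath is not
Gaussian, an atom can collide any number of times, and the memory decays only as
a power of time. We allow any mass and arbitrarily long mean free paths, so the
particle moves as a coherent wave between collisions, as it does in \cite{ESY1}.

We prove that this system is diffusive for all times at fixed parameters. We also
obtain the joint law of successive position measurements, and thus Brownian motion
as a process. To our knowledge this is the first proof of diffusion at fixed
parameters for a quantum particle in a gas, and the first for a bath filling the
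space that needs neither a large mass nor an internal degree of freedom.

\section{Statement of main results}

The particle has Hilbert space $\ell^2(\bZ^d)$, position $X$ and momentum
$P\in\bT^d=\bR^d/2\pi\bZ^d$. Its kinetic energy is $Je(P)$, where
$e(p)=\sum_j(1-\cos p_j)$ and $J>0$ is the inverse mass. The measure $dp$ on
$\bT^d$ has total mass one.

An atom has Hilbert space $L^2(\Omega)$ and Hamiltonian $h=-\frac12\Delta$. It
feels the potential $V_x$ when the particle is at $x$. Fix a real radial Schwartz
function $B\not\equiv0$ on $\bR^d$, and let $\wh B(q)=\int B(z)e^{-iq\cdot z}dz$.
We treat two models side by side.
\begin{itemize}
\item \emph{Bulk model.} Here $d\ge3$, $\Omega=\bR^d$ and $V_x(z)=B(z-x)$.
\item \emph{Surface model.} Here $d\ge1$, $\Omega=\bR^d\times(0,\infty)$ with
Dirichlet boundary condition, and $V_x(z,z_\perp)=B(z-x)\,b(z_\perp)$. The
function $b\ge0$ is bounded, compactly supported and not almost everywhere zero.
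For $d=2$ the particle moves on the wall of a three dimensional gas.
\end{itemize}
With $N$ atoms and coupling constant $\lambda>0$ the Hamiltonian is
\begin{equation}\label{H}
H=Je(P)+\sum_{i=1}^Nh_i+\lambda\sum_{i=1}^NV_X(z_i).
\end{equation}

The gas has density $n$, inverse temperature $\beta$ and Boltzmann statistics. Put
$\mu=(2\pi\beta)^{\dim\Omega/2}e^{-\beta h}$, and for bounded
$\Lambda\subset\Omega$ put $\gamma_\Lambda=n\,\mu^{1/2}1_\Lambda\mu^{1/2}$. The
number $N$ is Poisson with mean $\Tr\gamma_\Lambda$, and initially the atoms are
independent with state $\gamma_\Lambda/\Tr\gamma_\Lambda$. In the bulk these are
thermal wave packets centred at the points of a Poisson process. The particle
starts from a density matrix $\rho$, independently of the gas. We evolve with
$e^{-itH}$, trace out the atoms, average over $N$ and let $\Lambda\uparrow\Omega$.
The limit exists by Lemma \ref{lem:exp} and is denoted by $\rho_t=\cZ_t\rho$.

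Up to constants, the collision rate and the mean free path are
\[
\nu=n\lambda^2,\qquad \ell=J/\nu .
\]
The leading behaviour is described by a linear Boltzmann equation. Let
\begin{equation}\label{zeta}
\zeta(q,t)=(2\pi)^{-d}|\wh B(q)|^2\,e^{-|q|^2(t^2/\beta+it)/2}\,\zeta_\perp(t).
\end{equation}
In the bulk $\zeta_\perp=1$. On the surface
$\zeta_\perp(t)=\Tr[\mu_\perp e^{ith_\perp}b\,e^{-ith_\perp}b]$, where $h_\perp$
and $\mu_\perp$ are $h$ and $\mu$ for the half-line. In units of $\nu$, the
momentum jumps from $p$ to $p-q$ at the golden rule rate
\begin{equation}\label{rate}
r(p,q)=\int_\bR\zeta(q,t)\,e^{-itE(p,q)}dt,\qquad E(p,q)=J\big(e(p-q)-e(p)\big).
\end{equation}
This jump process $p(s)$ is reversible with respect to the probability density
$\phi_0\propto e^{-\beta Je(p)}$. For its stationary version we put
\[
D_0=\int_0^\infty\mathbb E\big[\sin p_1(s)\,\sin p_1(0)\big]\,ds .
\]
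We shall see that $D_0$ is bounded away from zero, uniformly for bounded $J$.

\begin{theorem}[Quantum Brownian motion in the bulk]\label{thm:bulk}
Fix $d\ge3$, $\beta$, $B$ and any $J_1>0$. There are $\delta_0>0$ and $C$ with the
following property. Suppose that $J\le J_1$ and
\[
\delta:=\ell^{-1/2}+\lambda\,\ell^{3d/2}\le\delta_0 .
\]
Then there are $D>0$ and a continuous probability density $\phi$ on $\bT^d$ such
that the following hold for every initial density matrix $\rho$.
\begin{enumerate}
\item[(i)] For $T>0$, $\xi\in\bR^d$ and $g\in L^\infty(\bT^d)$,
\[
\lim_{\e\to0}\Tr\big[\rho_{T/\e^2}\;e^{i\e\xi\cdot X/2}g(P)e^{i\e\xi\cdot X/2}\big]
=e^{-DT|\xi|^2}\int g\,\phi\,dp .
\]
\item[(ii)] Let $0<T_1<\dots<T_k$. Measure $X$ projectively at the times
$T_j/\e^2$, leaving the gas untouched, and call the outcomes $x_j$. As $\e\to0$,
$(\e x_1,\dots,\e x_k)$ converges in law to the positions at the times $T_j$ of a
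Brownian motion with generator $D\Delta$ started at $0$.
\item[(iii)] If the kernel of $\rho$ has finite support, then
$t^{-1}\Tr|X|^2\rho_t\to2dD$ as $t\to\infty$.
\item[(iv)] We have $|\nu J^{-2}D-D_0|\le C\delta$ and
$\|\phi-\phi_0\|_{L^1}\le C\delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Quantum Brownian motion on a surface]\label{thm:surf}
For the surface model with any $d\ge1$, Theorem \ref{thm:bulk} holds with
$\delta:=\ell^{-1/2}+\lambda$ and with constants that also depend on $b$. In
particular, (i)--(iv) hold for every $J$, $n$ and $\beta$ if $\lambda$ is small
enough.
\end{theorem}

The limits above do not involve $\lambda$, $n$ or $J$. Part (i) says that the
rescaled Wigner distribution converges weakly to the solution of
$\partial_Tf=D\Delta f$ whose initial datum is a point mass in space times
$\phi(p)$.

The hypothesis of Theorem \ref{thm:bulk} asks for a long mean free path and for
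each single atom to be a weak scatterer. It can be met for every mass by taking
the gas dense. It can also be met for every density by taking the particle heavy.
For example, if $d=3$ and $n=1$, it holds for $J=\lambda^{2-\alpha}$ with
$0<\alpha<2/9$ and $\lambda$ small. We do \emph{not} cover the bulk model in the
remaining weak coupling regime, where $J$ and $n$ are both fixed first and
$\lambda$ is then taken small. Nor do our results apply to static impurities or to
the phonon bath of \cite{DK}, whose memory decays more slowly.

The proof starts from the Duhamel expansion, in which each atom contributes one
connected piece of a graph. Since atoms disperse, the duration of such a piece has
a finite first moment. This does not suffice to sum the graphs in absolute value
for all times. We therefore resum \emph{all} self-energy insertions, so that every
line of the particle carries the exact evolution $\cZ_t$. The remaining skeleton
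graphs are summable on the whole time axis, provided that $\cZ_t$ is bounded
uniformly in $t$ in a suitable norm.

This uniform bound is the main technical theorem. Its source is unitarity, which
gives $\|\cZ_t\|\le1$ in the trace norm and accounts for the cancellations between
graphs. Collisions destroy spatial coherence, and this lets us pass from the trace
norm to a stronger norm adapted to the mean free path. Finally, the interaction
commutes with $X$. Because of this, one derivative of the self-energy in the wave
vector is enough to identify the heat equation, and the first moment provides that
derivative.

Several tools are borrowed. Skeleton expansions are standard in many-body physics,
and closing one by a bootstrap is in the spirit of the lace expansion \cite{BrS}.
The tree bound is that of \cite{KP}. The Markov approximation goes back to Davies
\cite{Da}, and the use of a weak and a strong norm to Doeblin and Fortet
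\cite{DoF}. The decomposition in the wave vector and the use of identities coming
from unitarity are central in \cite{DFP,DF,DK}.

\section{Proof of the uniform bound}\label{sec:bound}

Until the end of Section \ref{sec:relax}, the constants $C,c>0$ depend only on
$d,\beta,B,b,J_1$, with further dependence shown by a subscript. We decrease
$\delta_0$ finitely many times. Note that $\nu^{1/2}\le C\delta$. Convolution in
time over $[0,t]$ is written $*$, and a norm of a linear map means the induced
norm.

\subsection{The expansion}

Let $\cB$ be the space of kernels with
$|\rho|_1:=\sum_{x,y}|\rho(x,y)|<\infty$. It is dense in the trace class, and
$\|\rho\|_{\rm tr}\le|\rho|_1$. Put
\[
\cA\rho=-iJ[e(P),\rho],\qquad\cU_t=e^{t\cA},\qquad
\Pi_x^+\rho=|x\rangle\langle x|\rho,\qquad\Pi^-_x\rho=\rho|x\rangle\langle x| .
\]

A \emph{vertex} consists of a time, a side $\sigma=\pm$ and a site. A \emph{ring}
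$A$ is a finite set of vertices with distinct times. It is the collision history
of one atom. List first its vertices of side $-$ in increasing order of time, and
then those of side $+$ in decreasing order. If $s_1,\dots,s_k$ and $x_1,\dots,x_k$
are the times and sites in this order, define
\[
\omega(A)=n\Tr\big[\mu^{1/2}V_{x_1}(s_1)\cdots V_{x_k}(s_k)\mu^{1/2}\big],
\qquad V_x(s)=e^{ish}V_xe^{-ish}.
\]
This is invariant under translations in space and time. It does not depend on the
side of the latest vertex.

\begin{lemma}\label{lem:exp}
For $\rho\in\cB$ the limit $\cZ_t\rho$ exists in $\cB$, and
\begin{equation}\label{bare}
\cZ_t=\sum_{k\ge0}\ \int\limits_{0<t_1<\dots<t_k<t}\!\!\!\!d\mathbf t\,
\sum_{\boldsymbol\sigma,\mathbf x}\prod_{j=1}^k(-i\lambda\sigma_j)
\sum_{\mathcal P}\prod_{A\in\mathcal P}\omega(A)\;
\cU_{t-t_k}\Pi_{x_k}^{\sigma_k}\cU_{t_k-t_{k-1}}\cdots\Pi_{x_1}^{\sigma_1}\cU_{t_1}.
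\end{equation}
Here $\mathcal P$ runs over the partitions of the vertices into rings of size at
least two, and the series converges absolutely. The map $\cZ_t$ is a contraction
in the trace norm and is norm continuous in $t$ on $\cB$. It commutes with the
symmetries of the lattice, and its kernel satisfies
\begin{equation}\label{LR}
|\cZ_t(x,y;x',y')|\le g_t(x-x')g_t(y-y'),\qquad\sum_xg_t(x)e^{|x|}\le e^{3dJt}.
\end{equation}
The kernel of $\cU_{\pm t}$ satisfies the same bound.
\end{lemma}

\begin{proof}
For fixed $N$, expand $e^{\mp itH}$ in $\lambda$ and group the vertices by the
atom involved. The Poisson average turns the sum over distinct atoms into a
product of factors $\Tr[\gamma_\Lambda V_{x_1}(s_1)\cdots V_{x_k}(s_k)]$. Since
$\mu^{1/2}|V_x|^{1/2}$ is Hilbert--Schmidt, each factor is at most $nC^{|A|}$ in
modulus and converges to $\omega(A)$. We have
$\sum_x|\Pi_x^\pm\rho|_1=|\rho|_1$ and $|\cU_t|_1\le e^{2dJ|t|}$. Hence the series
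is dominated by $\exp(2dJt+n(e^{C\lambda t}-1))|\rho|_1$, and we may pass to the
limit. Continuity and the symmetries can be read off from the series. For a ring
with one vertex, $\omega(A)$ is a constant, and such rings cancel because
$\sum_x(\Pi_x^+-\Pi_x^-)=0$.

For finite $\Lambda$ the evolution is an average of partial traces of unitary
conjugations, so it is a trace norm contraction. To get \eqref{LR}, expand in $J$
instead of $\lambda$. The kernel becomes a sum over pairs of lattice paths, with a
factor of modulus $J/2$ for each jump. Each term also contains the expectation of
a product of unitaries acting on the gas, which has modulus at most one. Thus we
may take for $g_t$ the kernel of $\exp(tJ\sum_j\cos P_j)$. All these properties
survive the limit.
\end{proof}

\subsection{Renormalization}

Two rings $A,A'$ \emph{cross} if they contain times $a_1<a_1'<a_2<a_2'$ with
$a_i$ in one ring and $a_i'$ in the other. Each of them then has a vertex strictly
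between the first and last vertices of the other. A \emph{skeleton} is a nonempty
family of rings that is connected under crossing. The \emph{self-energy} is
\begin{equation}\label{Sigma}
\Sigma(t)=\sum_{k\ge2}\ \int\limits_{0=t_1<\dots<t_k=t}\!\!\!\!d\mathbf t\,
\sum_{\boldsymbol\sigma,\mathbf x}\prod_{j=1}^k(-i\lambda\sigma_j)
\sum_{\mathcal P\text{ skeleton}}\ \prod_{A\in\mathcal P}\omega(A)\;
\Pi_{x_k}^{\sigma_k}\cZ_{t_k-t_{k-1}}\cdots\cZ_{t_2-t_1}\Pi_{x_1}^{\sigma_1},
\end{equation}
where the integral is over $t_2,\dots,t_{k-1}$. The \emph{gaps} between
consecutive vertices now carry the exact evolution.

\begin{lemma}\label{lem:dyson}
For every bounded function $g$ on $\bZ^d$,
\begin{equation}\label{dyson}
\partial_t\cZ_t=\cA\cZ_t+(\Sigma*\cZ)(t),\qquad\Tr\big[g(X)\Sigma(t)\rho\big]=0 .
\end{equation}
\end{lemma}

\begin{proof}
In a term of \eqref{bare}, let $S$ be the connected component, under crossing, of
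the ring that contains the latest vertex. Suppose that a ring $A'\notin S$ has
times $a<a'$ with a vertex of $S$ between them. No ring of $S$ crosses $A'$, so
each lies entirely inside or entirely outside $[a,a']$. Both kinds occur, and
rings of different kinds do not cross. This contradicts the connectedness of $S$.

Hence every ring not in $S$ lies either before all of $S$ or within a single gap
of $S$. Conversely, arbitrary rings can be placed in these intervals without
changing $S$. Summing over them gives $\cZ=\cU+\cU*\Sigma*\cZ$, which is the first
identity. For the second, sum over the side of the latest vertex in \eqref{Sigma}.
This produces a commutator with $|x_k\rangle\langle x_k|$, whose trace against
$g(X)$ vanishes.
\end{proof}

\subsection{The norm}

Let $R=\lceil\ell\rceil$. Divide $\bZ^d$ into cubes of $R^d$ sites, with
projections $\chi_a$, and put
\[
\|\rho\|=\sum_{a,a'}\|\chi_a\rho\chi_{a'}\|_{\rm tr}.
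\]
For a function $f$ on $\bT^d$, let $\|f\|_\cF$ be the sum of the moduli of its
Fourier coefficients. Recall that $\|f\|_\cF\le C\|f\|_{C^d}$.

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item[(a)] $\|\rho\|_{\rm tr}\le\|\rho\|\le|\rho|_1\le R^d\|\rho\|$.
\item[(b)] Left or right multiplication by $e^{iq\cdot X}$ is an isometry. Left or
right multiplication by $f(P)$ has norm at most $2^d\|f\|_\cF$.
\item[(c)] $\sum_x\|\Pi_x^\pm\rho\|\le R^{d/2}\|\rho\|$.
\item[(d)] $\|\cU_t\|\le C(1+\nu|t|)^{2d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last inequality in (a), and (c), follow from the Cauchy--Schwarz inequality in
each block, since the trace norm dominates the Hilbert--Schmidt norm. The rest of
(a) is the triangle inequality. For (b), note that $e^{iq\cdot X}$ commutes with
$\chi_a$ and that a translated cube meets at most $2^d$ cubes.

For (d) we may assume that $\rho$ is supported in one block. There are at most
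$C(1+J|t|/R)^{2d}$ blocks within distance $R+6dJ|t|$ of it in both variables, and
each contributes at most $\|\cU_t\rho\|_{\rm tr}=\|\rho\|$. By \eqref{LR} the
other blocks contribute at most $2e^{-R}|\rho|_1\le C\|\rho\|$. Finally
$J/R\le\nu$.
\end{proof}

\subsection{Estimates on the Feynman graphs}

For a ring with times $s_1,\dots,s_k$, listed as above, put $s_{k+1}=s_1$ and
\[
\Phi(A)=\prod_{i=1}^k(1+|s_i-s_{i+1}|)^{-3/2}.
\]

\begin{lemma}\label{lem:ring}
We have $|\omega(A)|\le nC^k\Phi(A)$. Suppose moreover that $k=2$, or that we are
in the surface model. Then $\omega(A)$, as a function of the sites, is the Fourier
transform of a measure of total variation at most $nC^k\Phi(A)$.
\end{lemma}

\begin{proof}
In the bulk let $w_x(z)=(1+|z-x|^2)^{-d/2}$. The kernel of $e^{-ith}$ has modulus
$(2\pi|t|)^{-d/2}$ and $w_x\in L^2\cap L^\infty$. So $w_xe^{-ith}w_y$ has operator
norm at most $C(1+|t|)^{-3/2}$, uniformly in $x$ and $y$. The operator
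$w_x^2\mu^{1/2}w_x^{-1}$ is Hilbert--Schmidt, so $w_x^2e^{-ith}\mu w_y^2$ obeys
the same bound in the trace norm. Write $V_x=w_x^2\widetilde V_xw_x^2$ with
$\widetilde V_x$ bounded. Cyclicity of the trace gives the first claim.

In the surface model, $\omega(A)/n$ is the product of a trace over $L^2(\bR^d)$
and a trace over the half-line. Written in momentum variables, the first is the
Fourier transform of a measure of total variation at most
$C^k\|\wh B\|_\infty\|\wh B\|_{L^1}^{k-1}$. The second does not depend on the
sites. By the method of images, the kernel of $e^{-ith_\perp}$ is at most
$Czz'|t|^{-3/2}$ in modulus. The argument above, with $w(z)=(1+z^2)^{-1}$,
therefore bounds the second trace by $C^k\Phi(A)$. In particular
$|\zeta_\perp(t)|\le C(1+|t|)^{-3}$.

Now let $k=2$, in either model. Let $t$ and $x$ be the time and site of the later
vertex relative to the earlier one. A Gaussian integration gives
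\begin{equation}\label{two}
\omega(A)=n\int\zeta(q,t)e^{iq\cdot x}dq
\end{equation}
if the earlier vertex has side $+$, and the complex conjugate otherwise. From
\eqref{zeta},
\begin{equation}\label{zb}
\int|\zeta(q,t)|\,(1+|q||t|)^d\,dq\le C(1+|t|)^{-3}.
\end{equation}
In the bulk this follows by scaling $q$ and using $d\ge3$. On the surface it
follows from the bound on $\zeta_\perp$.
\end{proof}

The skeleton that consists of one ring with two vertices is called the
\emph{bubble}.

\begin{proposition}[Summation of skeletons]\label{prop:skel}
Let $K\ge1$ and let $\delta$ be small, depending on $K$. There are functions
$0\le W_K'\le W_K$ with
\begin{equation}\label{W}
\int_0^\infty(1+t)W_K(t)\,dt\le C_K\nu,\qquad\int_0^\infty W_K'(t)\,dt\le C_K\nu\delta,
\end{equation}
and with the following properties. Put arbitrary maps into the gaps of
\eqref{Sigma}.
\begin{enumerate}
\item[(a)] If they have norm $\|\cdot\|$ at most $K$, then the sum has norm at
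most $W_K(t)$. The skeletons other than the bubble contribute at most $W_K'(t)$.
\item[(b)] If the map in a gap of length $s$ has norm $|\cdot|_1$ at most
$e^{\alpha s}$, then the sum has norm $|\cdot|_1$ at most $e^{\alpha t}W_K(t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix the times, the sides and the partition. For the rings covered by the second
part of Lemma \ref{lem:ring}, insert the Fourier representation. The sum over the
site of each of their vertices is then a multiplication by a plane wave, which is
an isometry. For the other rings, bound $|\omega(A)|$ by its supremum and apply
Lemma \ref{lem:norm}(c) to one vertex after another.

From now on $A$ denotes just the set of times of a ring. After summing over the
sides, the norm in (a) is at most $\prod_A\fw(A)$, where
\[
\fw(A)=n\,(C\lambda KL_k)^k\sum_{\boldsymbol\sigma}\Phi(A),\qquad k=|A| .
\]
Here $L_k=R^{d/2}$ for $k\ge3$ in the bulk, and $L_k=1$ otherwise. In (b) the same
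bound holds with an extra factor $e^{\alpha t}$, since
$\sum_x|\Pi^\pm_x\rho|_1=|\rho|_1$. Let $W_K(t)$ be the integral of $\prod\fw(A)$
over all skeletons that begin at $0$ and end at $t$. Define $W_K'$ likewise,
leaving out the bubble.

Let $dA$ denote Lebesgue measure on ordered times, summed over $|A|\ge2$. Fix $k$
and the sides. In the region where $|s_i-s_{i+1}|$ is the largest of the $k$
cyclic differences, $1+\diam A\le k(1+|s_i-s_{i+1}|)$. This is absorbed by the
$i$th factor of $\Phi$. The other $k-1$ differences serve as coordinates, and
their factors are integrable. Hence
\[
\fa:=\int_{\min A=0}(1+\diam A)\,e^{2|A|}\,\fw(A)\,dA
\le n\sum_{k\ge2}(C_K\lambda L_k)^k\le C_K\nu .
\]
The terms with $k\ge3$ contribute at most $C_K\nu\lambda L_3^3\le C_K\nu\delta$.
We may assume $\fa\le1$.

For a fixed ring $A$ we claim that
\begin{equation}\label{tree}
\sum_{m\ge0}\frac{2^m}{m!}\int1\big[\{A,A_1,\dots,A_m\}\text{ is a skeleton}\big]
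\prod_{i=1}^m\fw(A_i)\,dA_i\le e^{\fa|A|}.
\end{equation}
Bound the indicator by the number of spanning trees of the crossing graph, rooted
at $A$. The contribution $G_j(A)$ of the trees of height at most $j$ satisfies
$G_0=1$ and
\[
G_{j+1}(A)=\exp\int_{A'\text{ crosses }A}2\,\fw(A')\,G_j(A')\,dA' .
\]
A ring $A'$ that crosses $A$ straddles one of its vertices. The translates of $A'$
that do so have measure at most $|A|\diam A'$. By induction
$G_j(A)\le e^{\fa|A|}$, which proves \eqref{tree}.

In a skeleton with $m+1$ rings, take as root a ring $A$ of largest diameter. The
duration of the skeleton is at most $(m+1)\diam A\le2^m\diam A$. By translation
invariance we may normalize $\min A=0$. Then \eqref{tree} gives
$\int(1+t)W_K\le\fa$. The skeletons with $m\ge1$ contribute to $\int W_K$ at most
$\int_{\min A=0}\fw(A)(e^{\fa|A|}-1)\,dA\le\fa^2\le C_K\nu\delta$. Single rings
with $k\ge3$ were estimated above.
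\end{proof}

\subsection{The main contribution is the bubble}

By \eqref{two} and the evenness of $\zeta$ in $q$, the bubble with a map $\cT$ in
its gap is
\[
\cS_t[\cT]\rho=-\nu\int dq\,\Big[e^{iq\cdot X},\,
\cT\Big(\zeta(q,t)\,e^{-iq\cdot X}\rho-\overline{\zeta(q,t)}\,\rho\,e^{-iq\cdot X}\Big)\Big].
\]
Its norm is at most $C\nu(1+t)^{-3}\|\cT\|$. We have
$\cU_t(e^{-iq\cdot X}\cU_{-t}\rho)=e^{-iq\cdot X}e^{-itE(P,q)}\rho$, together with
the adjoint identity. The derivatives of $E(p,q)$ in $p$ are $O(|q|)$, so
\[
\|e^{-itE(\cdot,q)}\|_{C^d}\le C(1+|q||t|)^d .
\]
By \eqref{zb} it follows that $\|\cS_t[\cU_t]\,\cU_{-t}\|\le C\nu(1+t)^{-3}$, and
\begin{gather*}
\int_0^\infty\cS_t[\cU_t]\,\cU_{-t}\,dt=\nu\cM,\qquad
\cM\rho=\cG\rho-\Gamma(P)\rho-\rho\,\overline\Gamma(P),\\
\cG\rho=\int dq\;e^{-iq\cdot X}\big(\Gamma_q(P)\rho+\rho\,\overline{\Gamma_q}(P)\big)e^{iq\cdot X}.
\end{gather*}
Here $\Gamma_q(p)=\int_0^\infty\zeta(q,t)e^{-itE(p,q)}dt$ and
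$\Gamma=\int\Gamma_q\,dq$. We have $\int\|\Gamma_q\|_{C^d}\,dq\le C$, so
$\|\cM\|\le C$.

Note that $2\re\Gamma_q(p)=r(p,q)$. In the bulk, with $E=E(p,q)$,
\[
r(p,q)=\frac{|\wh B(q)|^2}{(2\pi)^d}\,\frac{\sqrt{2\pi\beta}}{|q|}
\exp\Big(-\frac{\beta\,(E+|q|^2/2)^2}{2|q|^2}\Big).
\]
On the surface one replaces $E$ by $E+E'$ and integrates against the distribution
of the energy $E'$ absorbed in the normal direction. This is a finite, nonzero,
positive measure, and reflecting it multiplies it by $e^{-\beta E'}$. In both
models, therefore, $r(p,q)=e^{-\beta E}r(p-q,-q)$, which is the reversibility
stated earlier. There is also a fixed ball $U\subset\bR^d$ such that
\begin{equation}\label{doeblin}
r(p,q)\ge c\qquad\text{for all }p\in\bT^d,\ q\in U .
\end{equation}
In particular $\re\Gamma\ge c$, and $\|e^{-s\Gamma}\|_\cF\le C(1+s)^de^{-cs}$.

Let $\cN_t\rho=\cU_t\big(e^{-\nu t\Gamma(P)}\rho\,e^{-\nu t\overline\Gamma(P)}\big)$.
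This is the semigroup generated by $\cA+\nu(\cM-\cG)$, the evolution without the
gain term. By Lemma \ref{lem:norm}(b),(d),
\begin{equation}\label{N}
\|\cN_t\|\le C_1e^{-c_1\nu t}.
\end{equation}
The next lemma expresses the loss of coherence in a collision.

\begin{lemma}\label{lem:gain}
For every $\e>0$ there is a translation invariant map $\cG_\e$ with
\[
\|\cG-\cG_\e\|\le\e,\qquad\|\cG_\e\rho\|\le C_\e\|\rho\|_{\rm tr}.
\]
\end{lemma}

\begin{proof}
The factors $e^{\pm iq\cdot X}$ are periodic in $q$. So we may periodize
$q\mapsto\Gamma_q$ and regard it as an element of $L^1(\bT^d;\cF)$. By dominated
convergence it depends continuously on $J\in[0,J_1]$. It can therefore be
approximated in this space, uniformly in $J$, by trigonometric polynomials in
$(q,p)$ of bounded degree and with bounded coefficients. Define $\cG_\e$ with such
a polynomial in place of $\Gamma_q$. Lemma \ref{lem:norm}(b) gives the first
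bound.

The map $\rho\mapsto\int_{\bT^d}e^{iq\cdot a}e^{-iq\cdot X}\rho\,e^{iq\cdot X}dq$
keeps only the diagonal $x-y=a$ of the kernel. Thus $\cG_\e$ is a finite linear
combination of maps that shift the kernel and then keep one diagonal. The second
bound follows from $\sum_x|\rho(x+a,x)|\le\|\rho\|_{\rm tr}$ and Lemma
\ref{lem:norm}(a).
\end{proof}

\begin{lemma}\label{lem:markov}
Let $t_0=\nu^{-1/2}$. Suppose that $\|\cZ_s\|\le K$ for $s\le t$, and that
$\delta$ is small depending on $K$. Then
\begin{equation}\label{mk1}
\|(\Sigma*\cZ)(t)-\nu\cM\cZ_t\|\le C_K\nu\big(\delta+1[t\le t_0]\big).
\end{equation}
If $t\ge t_0$, then also
\begin{equation}\label{mk2}
\Big\|\int_0^{t_0}\Sigma(s)\,\cU_{-s}\,ds-\nu\cM\Big\|\le C_K\nu\delta .
\end{equation}
\end{lemma}

\begin{proof}
Proposition \ref{prop:skel} gives $\|\Sigma*\cZ\|\le C_K\nu$ on $[0,t]$. This
proves \eqref{mk1} for $t\le t_0$, so let $t\ge t_0$. For $s\le t_0$ we have
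$\|\cU_{\pm s}\|\le C$, and \eqref{dyson} yields
\[
\|\cZ_s-\cU_s\|+\|\cZ_{t-s}-\cU_{-s}\cZ_t\|\le C_K\nu t_0\le C_K\delta .
\]
In \eqref{mk2} the skeletons other than the bubble contribute $O_K(\nu\delta)$ by
\eqref{W}. Replacing $\cS_s[\cZ_s]$ by $\cS_s[\cU_s]$ costs the same. Extending
the integral to infinity then costs $C\nu t_0^{-2}$. This proves \eqref{mk2}.

For \eqref{mk1}, the range $s>t_0$ in $\int_0^t\Sigma(s)\cZ_{t-s}ds$ contributes
at most $C_K\nu/t_0$ by \eqref{W}. In the remaining range replace $\cZ_{t-s}$ by
$\cU_{-s}\cZ_t$ and use \eqref{mk2}.
\end{proof}

\subsection{The main technical theorem}

\begin{theorem}\label{thm:K}
There is a constant $K$ such that, for $\delta\le\delta_0$,
\[
\sup_{t\ge0}\|\cZ_t\|\le K .
\]
\end{theorem}

\begin{proof}
With $C_1\ge1$ and $c_1$ from \eqref{N}, choose $\e=c_1/(8C_1)$ in Lemma
\ref{lem:gain}, and put $K=2C_1(1+C_\e/c_1)$. Since $\|\cZ_t\|$ is continuous and
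$\|\cZ_0\|=1$, it suffices to show that the bound $2K$ on $[0,t]$ implies the
bound $K$ at $t$. By \eqref{dyson},
\[
\cZ_t=\cN_t+\int_0^t\cN_{t-s}\Big(\nu\cG_\e\cZ_s+\nu(\cG-\cG_\e)\cZ_s
+\big[(\Sigma*\cZ)(s)-\nu\cM\cZ_s\big]\Big)ds .
\]
Unitarity enters through the first term in the integral:
\[
\|\cG_\e\cZ_s\rho\|\le C_\e\|\cZ_s\rho\|_{\rm tr}\le C_\e\|\rho\|_{\rm tr}\le C_\e\|\rho\| .
\]
This estimate does not involve $K$. Using \eqref{N} and \eqref{mk1} we obtain
\[
\|\cZ_t\|\le C_1+\frac{C_1}{c_1}(C_\e+2\e K)+C_K(\delta+\nu t_0)\le\frac{3K}4+C_K\delta .
\]
The right side is at most $K$ if $\delta_0$ is small.
\end{proof}

From now on $K$ is fixed and $W=W_{2K}$. Thus $\|\Sigma(t)\|\le W(t)$ for all $t$,
and $\theta(t):=\int_t^\infty W$ satisfies $\int\theta\le C\nu$.

\section{Computation of the long time limit and convergence to a Brownian motion}

\subsection{Relaxation of the momentum}\label{sec:relax}

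The momentum density of $\rho\in\cB$ is
$\wh\rho(p)=\sum_{x,y}\rho(x,y)e^{-ip\cdot(x-y)}$. It satisfies
$\Tr[g(P)\rho]=\int g\,\wh\rho\,dp$. Let $\cY$ be the space of these functions,
with the quotient norm $\|y\|=\inf\{\|\rho\|:\wh\rho=y\}$. Then
\[
\|y\|_{L^1}\le\|y\|\le\|y\|_\cF\le R^d\|y\| .
\]
A translation invariant map $\cT$ on $\cB$ induces a map $\wh\cT$ on $\cY$ with
$\|\wh\cT\|\le\|\cT\|$. For example $\wh\cU_t=1$, and $\wh\cM$ is the forward
generator of the jump process \eqref{rate}. Let $\cY_0=\{y:\int y\,dp=0\}$ and
\[
\Theta(t)=\int_t^\infty\wh\Sigma(s)\,ds,\qquad\cL=\Theta(0).
\]
These maps take values in $\cY_0$ by \eqref{dyson}. By \eqref{mk2} and \eqref{W},
\begin{equation}\label{LM}
\|\cL-\nu\wh\cM\|\le C\nu\delta .
\end{equation}

Call a function $\eta\ge0$ on $[0,\infty)$ \emph{transient} if it is bounded,
integrable and tends to zero. The function $\theta$ is transient, and so is the
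convolution of a transient function with a nonnegative integrable one.

\begin{proposition}\label{prop:relax}
On $\cY_0$ we have $\|e^{t\cL}\|\le Ce^{-c\nu t}$, and $\|\wh\cZ_t\|\le\eta(t)$
for a transient function $\eta$. There is a unique $\phi\in\cY$ with $\cL\phi=0$
and $\int\phi\,dp=1$. It satisfies $\|\phi-\phi_0\|\le C\delta$.
\end{proposition}

\begin{proof}
The total jump rate is bounded, and some convolution power of the indicator of $U$
is bounded below on the torus. By \eqref{doeblin}, $e^{\wh\cM}$ therefore has a
transition density bounded below by $c$. Doeblin's argument gives
$\|e^{s\wh\cM}y\|_{L^1}\le Ce^{-cs}\|y\|_{L^1}$ for $y\in\cY_0$.

To pass to the norm of $\cY$, write
\[
e^{s\wh\cM}y=e^{-2s\re\Gamma}y+\int_0^se^{-2(s-s')\re\Gamma}
\big(\wh\cG_\e+(\wh\cG-\wh\cG_\e)\big)e^{s'\wh\cM}y\,ds' .
\]
The map $\wh\cG_\e$ reads and produces only finitely many Fourier coefficients, so
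$\|\wh\cG_\e y\|\le C_\e\|y\|_{L^1}$. Also
$\|e^{-2s\re\Gamma}\|_\cF\le Ce^{-cs}$. For a sufficiently small $c'>0$, the
quantity $M=\sup_{s\le S}e^{c's}\|e^{s\wh\cM}y\|$ thus satisfies
$M\le C_\e\|y\|+C\e M$ for every $S$. Taking $\e$ small, we get
$\|e^{s\wh\cM}\|\le Ce^{-cs}$ on $\cY_0$.

By \eqref{LM} and Duhamel's formula the bound on $e^{t\cL}$ follows. Hence $\cL$
is invertible on $\cY_0$, with inverse of norm at most $C/\nu$. We take
$\phi=\phi_0-\cL^{-1}(\cL\phi_0)$ and use $\wh\cM\phi_0=0$.

Finally, let $u(t)=\wh\cZ_ty$ with $y\in\cY_0$. The equation $\dot u=\wh\Sigma*u$
can be written as $\partial_t(u+\Theta*u)=\cL u$. Therefore
\[
u=e^{t\cL}y-\Theta*u-e^{t\cL}*\cL\,\Theta*u .
\]
It follows that $\|u\|\le Ce^{-c\nu t}\|y\|+k*\|u\|$, where
$k=\theta+C\nu e^{-c\nu t}*\theta$. Since $\int k\le C\nu\le\frac12$, we may take
$\eta=\sum_{j\ge0}k^{*j}*Ce^{-c\nu t}$.
\end{proof}

By uniqueness, $\phi$ is invariant under the symmetries of the lattice. We also
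record that
\[
D_0=\int\sin p_1\;(-\wh\cM)^{-1}(\phi_0\sin p_1)\,dp\ge c .
\]
Indeed, the generator of the jump process is self-adjoint and nonpositive on
$L^2(\phi_0\,dp)$, with norm at most $C$.

\subsection{The heat equation}

For a wave vector $\kappa\in\bR^d$ put
$\cJ_\kappa\rho=e^{i\kappa\cdot X/2}\rho\,e^{i\kappa\cdot X/2}$ and
$\cT^\kappa=\cJ_\kappa\cT\cJ_{-\kappa}$. The map $\cT^\kappa$ is translation
invariant if $\cT$ is, and it has the same norm. Its kernel is that of $\cT$
multiplied by $e^{i\kappa\cdot(x-x'+y-y')/2}$, which also makes sense for complex
$\kappa$. The map $\wh\cA^\kappa$ is multiplication by
\begin{equation}\label{Ak}
2iJ\sum_j\sin(\kappa_j/2)\sin p_j=i\kappa\cdot v(p)+O(|\kappa|^3),\qquad v_j(p)=J\sin p_j .
\end{equation}

\begin{lemma}\label{lem:der}
For real $\kappa$ we have
$\|\partial_{\kappa_j}\Sigma^\kappa(t)\|\le C(1+Jt+\log R)\,W(t)$.
\end{lemma}

\begin{proof}
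The maps $\Pi_x^\pm$ commute with $\cJ_\kappa$. So $\Sigma^\kappa$ is given by
\eqref{Sigma} with $\cZ^\kappa$ in the gaps. For $|\im\kappa|\le1$, \eqref{LR}
gives $|\cZ_s^\kappa|_1\le e^{6dJs}$. By Proposition \ref{prop:skel}(b),
$\Sigma^\kappa(t)$ is analytic in this strip and has norm at most
$R^de^{6dJt}W(t)$. For real $\kappa$ the norm is at most $W(t)$. By the three
lines theorem it is at most $3W(t)$ when
$|\im\kappa|\le(1+6dJt+d\log R)^{-1}$. Now apply Cauchy's estimate.
\end{proof}

Put $\Theta_\kappa(t)=\int_t^\infty\wh\Sigma^\kappa$ and
$\cL_\kappa=\wh\cA^\kappa+\Theta_\kappa(0)$. By Lemma \ref{lem:der}, \eqref{W} and
dominated convergence,
\[
\cL_\kappa=\cL+\sum_j\kappa_j\cL_j'+o(|\kappa|),\qquad
\|\cL_j'-iv_j\|\le C\nu(1+\log R)\le CJ\delta .
\]
The map $\wh\Sigma^\kappa$ takes values in $\cY_0$ for every $\kappa$, by the
second identity in \eqref{dyson}. Since $\phi$ is even, $\cL_j'\phi\in\cY_0$. We
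can therefore define
\[
\phi_j'=-\cL^{-1}\cL_j'\phi\in\cY_0,\qquad
\phi_\kappa=\phi+\sum_j\kappa_j\phi_j',\qquad D=-i\int v_1\phi_1'\,dp .
\]
Then $\cL_\kappa\phi_\kappa=o(|\kappa|)$. By the lattice symmetries,
$-i\int v_k\phi_j'\,dp$ equals $D$ for $k=j$ and vanishes otherwise. From
\eqref{LM} and Proposition \ref{prop:relax},
\begin{equation}\label{D}
D=\frac{J^2}\nu\big(D_0+O(\delta)\big).
\end{equation}
In particular $\re D>0$. In the rest of the paper the parameters are fixed, and
constants may depend on them.

\begin{proposition}\label{prop:heat}
Let $\|\rho\|\le1$. Let $y(t)$ be the momentum density of $\cJ_\kappa\cZ_t\rho$,
and let $m(t)=\int y(t)\,dp=\Tr[e^{i\kappa\cdot X}\cZ_t\rho]$. There is a
transient function $\eta_*$ such that, as $\kappa\to0$, uniformly in $t$ and
$\rho$,
\begin{align}
\|y(t)-m(t)\phi_\kappa\|&\le\eta_*(t)+o(|\kappa|),\label{u}\\
|m(t)-e^{-D|\kappa|^2t}m(0)|&\le C|\kappa|+o(|\kappa|^2)\,t .\label{m}
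\end{align}
\end{proposition}

\begin{proof}
We have $\dot y=\wh\cA^\kappa y+\wh\Sigma^\kappa*y$ and $|m|\le1$. Theorem
\ref{thm:K} gives $\|y\|\le K$. So $u=y-m\phi_\kappa$ is bounded, and it lies in
$\cY_0$. Integrating the equation over $p$ removes the self-energy, and by
\eqref{Ak}
\begin{equation}\label{mdot}
\dot m=\int\wh\cA^\kappa y\,dp=-D|\kappa|^2m+O(|\kappa|^3)+O(|\kappa|\,\|u\|).
\end{equation}
Integration by parts gives
$\wh\Sigma^\kappa*m=m\,\Theta_\kappa(0)-m(0)\Theta_\kappa-\Theta_\kappa*\dot m$.
Hence $\dot u=\wh\Sigma*u+f$, where
\begin{equation}\label{f}
f=\wh\cA^\kappa u+(\wh\Sigma^\kappa-\wh\Sigma)*u+m\,\cL_\kappa\phi_\kappa
-\big(\dot m+\Theta_\kappa*\dot m+m(0)\Theta_\kappa\big)\phi_\kappa .
\end{equation}
The function $f$ takes values in $\cY_0$, because $\dot u$ and $\wh\Sigma*u$ do.
Variation of constants and Proposition \ref{prop:relax} give
\begin{equation}\label{voc}
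\|u(t)\|\le\eta(t)\|u(0)\|+(\eta*\|f\|)(t).
\end{equation}

By Lemma \ref{lem:der},
$\|\wh\Sigma^\kappa(t)-\wh\Sigma(t)\|\le C|\kappa|(1+t)W(t)$, and $(1+t)W$ is
integrable. Using only that $u$ is bounded, we get $\|f\|\le C\theta+C|\kappa|$.
By \eqref{voc}, $\|u\|\le\eta_1+C|\kappa|$ with $\eta_1$ transient. Insert this
into \eqref{mdot} and \eqref{f}. We obtain $\|f\|\le\eta_2+o(|\kappa|)$ with
$\eta_2$ transient, and \eqref{voc} now gives \eqref{u}. Substituting \eqref{u}
into \eqref{mdot} and integrating proves \eqref{m}.
\end{proof}

\begin{proof}[Proof of (i) and (iv)]
Since $\cZ_t$ is a trace norm contraction, it suffices to take $\rho\in\cB$. Apply
Proposition \ref{prop:heat} with $\kappa=\e\xi$ and $t=T/\e^2$. As $m(0)\to1$, we
find that $y(t)\to e^{-DT|\xi|^2}\phi$ in $\cY$, and hence in $L^1$. This is (i).

Taking $\xi=0$ shows that $\phi$ is a limit of probability densities. It is
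continuous because $\|\phi\|_\cF<\infty$. Changing $\xi$ to $-\xi$ conjugates $m$,
so $e^{-DT|\xi|^2}$ is real for all $T$. Therefore $D$ is real, and it is positive
by \eqref{D}. Part (iv) is contained in \eqref{D} and Proposition
\ref{prop:relax}.
\end{proof}

\begin{proof}[Proof of (iii)]
By \eqref{LR}, $y(t)$ is analytic in $\kappa$. Let a prime denote
$\partial_{\kappa_j}$ at $\kappa=0$, and evaluate all unprimed quantities at
$\kappa=0$. Then $\dot m=0$ and $u(t)\to0$. Moreover
$\dot m'=i\int v_ju\,dp\to0$ and $(m\cL_\kappa\phi_\kappa)'=0$. By Lemma
\ref{lem:der}, $\|\wh\Sigma'\|$ is integrable and $\Theta'(t)\to0$.

Differentiating \eqref{f}, we see that $f'$ is bounded and tends to zero. Since
$\dot u'=\wh\Sigma*u'+f'$, the bound \eqref{voc} applies to $u'$ and gives
$u'(t)\to0$. By \eqref{Ak}, and since $\int v_j\phi\,dp=0$,
\[
\frac d{dt}\Tr X_j^2\rho_t=-\partial_{\kappa_j}^2\dot m\big|_{\kappa=0}
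=-2i\int v_j\,(m'\phi+\phi_j'+u')\,dp\longrightarrow2D .
\]
Summing over $j$ proves (iii).
\end{proof}

\subsection{Successive measurements}

It remains to prove (ii), and again we may take $\rho\in\cB$. A measurement does
not reset the gas, so we must control the rings that straddle a measurement time.

Put $\tau_j=T_j/\e^2$ and $\kappa_j=\e\xi_j$ with $\xi_j\in\bR^d$, and let
\[
\cD_\kappa=\sum_xe^{i\kappa\cdot x}\,\Pi_x^+\Pi_x^- .
\]
For $0\le s\le t$, define $\cZ_{t,s}$ as follows. Start from a product state at
time $s$ and evolve to time $t$, applying $\cD_{\kappa_j}$ to the particle at each
$\tau_j\in(s,t]$. Then trace out the gas and take the infinite volume limit. The
characteristic function of the outcomes is
\[
\mathbb E\,e^{i\sum_j\kappa_j\cdot x_j}=\Tr\cZ_{\tau_k,0}\,\rho .
\]
Each $\cZ_{t,s}$ is a trace norm contraction. The expansion \eqref{bare} and the
proof of Lemma \ref{lem:dyson} apply with the maps $\cD_{\kappa_j}$ inserted into
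the free flights. We get a self-energy $\Sigma_{t,s}$, given by \eqref{Sigma} with
the maps $\cZ_{\cdot,\cdot}$ in the gaps. It satisfies the second identity in
\eqref{dyson}, and it equals $\Sigma(t-s)$ if there is no measurement in $(s,t]$.

Let $\tau$ be the last measurement time in $(s,t]$. Variation of constants gives
\begin{equation}\label{meas}
\cZ_{t,s}=\cZ_{t-\tau}\cZ_{\tau,s}+\int_\tau^t\cZ_{t-t'}F_{t'}\,dt',\qquad
F_{t'}=\int_s^\tau\Sigma_{t',s'}\cZ_{s',s}\,ds' .
\end{equation}
The range of $\cZ_{\tau,s}$ consists of diagonal kernels, on which $\|\cdot\|$ is
the trace norm. Hence $\|\cZ_{\tau,s}\|\le1$.

Suppose that all the maps $\cZ_{\cdot,\cdot}$ up to time $t$ have norm at most
$2K$. Proposition \ref{prop:skel} then gives
\[
\int_\tau^t\|F_{t'}\|\,dt'\le2K\int_0^\infty s'\,W(s')\,ds'\le C_K\nu .
\]
By \eqref{meas}, $\|\cZ_{t,s}\|\le K+C_K\nu\le3K/2$ for $\delta_0$ small. If there
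is no measurement in $(s,t]$, the bound is $K$ by Theorem \ref{thm:K}. Between
measurement times $\cZ_{t,s}$ is norm continuous in $t$, uniformly in $s$. At
these times its norm is at most one. By continuity, the bound $3K/2$ and the bound
on $F$ hold for all times, uniformly in $\e$.

Now take $s=0$ and $\kappa=O(\e)$, and apply \eqref{m} to both terms of
\eqref{meas}. Since $\Tr[e^{i\kappa\cdot X}F_{t'}\rho]=0$, the integral
contributes only the error in \eqref{m}, multiplied by $\int\|F\|$. Thus, for
$\tau_{j-1}\le t<\tau_j$,
\[
\Tr\big[e^{i\kappa\cdot X}\cZ_{t,0}\rho\big]
=e^{-D|\kappa|^2(t-\tau_{j-1})}\Tr\big[e^{i\kappa\cdot X}\cZ_{\tau_{j-1},0}\rho\big]+o(1)
\]
as $\e\to0$. For $j=1$ we put $\tau_0=T_0=0$, and this is \eqref{m} itself.
Finally,
$\Tr[e^{i\kappa\cdot X}\cD_{\kappa_j}\rho']=\Tr[e^{i(\kappa+\kappa_j)\cdot X}\rho']$
for every $\rho'$. Working backwards from $j=k$ we obtain
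\[
\lim_{\e\to0}\mathbb E\,e^{i\e\sum_j\xi_j\cdot x_j}
=\exp\Big(-D\sum_{j=1}^k(T_j-T_{j-1})\,|\xi_j+\dots+\xi_k|^2\Big).
\]
This is the characteristic function of the Brownian motion in (ii). Theorems
\ref{thm:bulk} and \ref{thm:surf} are proved. \qed

\end{document}
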